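\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Var}{Var}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\title[Cutoff profile of brickwork circuits]{Annihilating walls and the cutoff profile\\ of random brickwork circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a chain of $n$ qudits of dimension $q$, acted on by a brickwork of independent Haar-random two-site gates. At what depth do its first $k$ moments become those of a Haar-random unitary? The spectral gap does not locate this depth, because passing to relative error costs a factor exponential in $n$. For two copies the circuit is a system of annihilating domain walls. Subtracting ghost pairs, analogous to those in \'Sniady's work on particle annihilation, turns its evolution into a determinant. We show that this determinant governs every fixed number of copies. For all $q,k\ge2$, the relative $k$-design error at depth $d$ is $\exp(\binom k2\lambda)-1+o(1)$, where $\lambda=\frac{q^2-1}{4q}\,n\,(\frac{2q}{q^2+1})^d$, whenever $\lambda$ is of order one. The circuit therefore has a cutoff with a bounded window, at a location that does not depend on $k$, and its design depth is determined up to rounding.
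\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}

Place qudits of dimension $q\ge2$ at the sites $1,\dots,n$ of an open chain. In layer $j$, apply an independent Haar-random gate to each pair of sites $(x,x+1)$ with $x\equiv j\pmod 2$. The product $U$ of the first $d$ layers is the \emph{brickwork circuit} of depth $d$. Its \emph{moment map} on $k$ copies is
\[
\Phi(X)=\EE\bigl[U^{\otimes k}X(U^*)^{\otimes k}\bigr].
\]
Let $\Pi$ be the moment map of a Haar-random unitary on the whole chain, and write $\Theta\preceq\Theta'$ when $\Theta'-\Theta$ is completely positive. The \emph{relative design error} $\varepsilon_k(n,d)$ is the least $\varepsilon$ such that
\[
(1-\varepsilon)\Pi\preceq\Phi\preceq(1+\varepsilon)\Pi .
\]
It is nonincreasing in $d$. The \emph{design depth} $d_k(n,\varepsilon)$ is the least $d$ with $\varepsilon_k(n,d)\le\varepsilon$. \emph{What is the design depth, and how does the error fall as this depth is approached?}

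Circuits obtained from the brickwork by deleting suitable gates form designs in logarithmic depth \cite{SHH,LL}, and those papers asked about the brickwork itself. For $k=2$ the order $\log n$ has recently been established \cite{Two}, and a semi-empirical formula for the depth was proposed in \cite{BAC}. For $k\ge3$ the methods used for two copies break down, since the weights of the associated lattice model are no longer positive.

\subsection{Walls and ghosts}

With two copies, each site carries either the identity or the swap. Under the averaged gates, the walls between these two labels perform random walks and annihilate when they meet. Each step has total weight
\[
\gamma=\frac{2q}{q^2+1}.
\]
The number of walls changes in time, so their evolution is not a Karlin--McGregor determinant.

\'Sniady \cite{Sni}, building on \cite{SU}, treats this difficulty by keeping annihilated particles as \emph{ghost pairs}. The particle count is then constant, survivors contribute a determinant, and summing over the ghosts gives a Pfaffian of pairwise annihilation weights. The walls have a similar structure. Subtracting the ghost pairs from a configuration gives a vector that evolves by a determinant, and from it we read off the two-copy moment map exactly.

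We then return to annihilating walls with modified step weights, which bound a fractional moment of the purity. This bound shows that anything involving three or more copies at once decays faster than $\gamma^d$. Only the $\binom k2$ kinds of two-copy wall remain.

\subsection{Main results}

\subsubsection{The limit profile}

Put
\[
\lambda=\lambda(n,d)=\frac{q^2-1}{4q}\,n\gamma^d .
\]

\begin{theorem}[Limit profile]\label{thm:main}
Fix $q\ge2$ and $k\ge2$. Let $n\to\infty$ with $d=\log_{1/\gamma}n+O(1)$. Then
\[
\varepsilon_k(n,d)=\exp\Bigl(\tbinom k2\lambda\Bigr)-1+o(1).
\]
This error is asymptotically attained by a product input and a product measurement:
\begin{equation}\label{eq:moments}
\EE\Bigl[\bigl(q^n\,|\langle0^n|U|0^n\rangle|^2\bigr)^k\Bigr]=k!\,\exp\Bigl(\tbinom k2\lambda\Bigr)+o(1).
\end{equation}
\end{theorem}

Monotonicity in $d$ gives the following consequence.

\begin{corollary}[Cutoff and design depth]\label{cor:depth}
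Fix $q,k\ge2$ and let $n\to\infty$. The error $\varepsilon_k(n,d)$ tends to $\infty$ if $d-\log_{1/\gamma}n\to-\infty$, and to $0$ if $d-\log_{1/\gamma}n\to+\infty$. For fixed $\varepsilon>0$,
\[
d_k(n,\varepsilon)=\Biggl\lceil\log_{1/\gamma}\frac{(q^2-1)\,k(k-1)\,n}{8q\,\ln(1+\varepsilon)}+o(1)\Biggr\rceil .
\]
\end{corollary}

\subsubsection{Example: qubits}

For $q=2$ we have $\gamma=4/5$ and
\[
d_k(n,\varepsilon)=\Bigl\lceil\log_{5/4}\frac{3k(k-1)\,n}{16\ln(1+\varepsilon)}+o(1)\Bigr\rceil .
\]
On a long chain, a $3$-design needs about five more layers than a $2$-design, and a $10$-design about seventeen more. For $k=2$, Belkin, Allen and Clark \cite{BAC} proposed $\log_{5/4}(3n/(\pi^2\varepsilon))$. The corollary confirms their leading term. In the limit of fixed $\varepsilon$ and large $n$, it replaces $3/(\pi^2\varepsilon)$ by $3/(8\ln(1+\varepsilon))$.

\subsection{Prior work}

\subsubsection{Design depth}

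Brand\~ao, Harrow and Horodecki \cite{BHH} proved that linear depth suffices, by bounding a spectral gap. The gap is now understood uniformly in $k$ \cite{BH,DF}. Logarithmic depth for circuits made of blocks is due to Schuster, Haferkamp and Huang \cite{SHH} and to LaRacuente and Leditzky \cite{LL}; engineered circuits with nearly optimal parameters appear in \cite{LH}. For the plain brickwork, LaRacuente \cite{LaR} obtained additive-error $k$-designs in almost logarithmic depth. Logarithmic depth was proved for state $2$-designs in \cite{HHRH} and for unitary $2$-designs in \cite{Two}. See also \cite{Uns} on unstructured circuits. We know of no published proof of the leading constant for $k\ge3$, or of the limit profile of the design error.

\subsubsection{Two copies}

The domain wall description goes back to \cite{NVH,Hun}. Dalzell, Hunter-Jones and Brand\~ao \cite{DHB} used it to locate the threshold $\log_{1/\gamma}n$ for the collision probability. The free-fermion structure behind Section~\ref{sec:two} is classical for the kinetic Ising chain \cite{Fel} and has been used for circuit purities \cite{Zni}.

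\subsubsection{The dilute wall picture}

Moments of the form \eqref{eq:moments} were predicted from a dilute gas of walls by Christopoulos, Chan and De Luca \cite{CCD}; see \cite{LDT} for random tensor networks. Section~\ref{sec:global} proves this picture for the brickwork, in a norm that controls all input states at once.

\subsubsection{Borrowed tools}

The use of the Choi operator and of overlapping Haar blocks follows \cite{SHH}. Lemma~\ref{lem:smooth} is an argument of Nash type, as in \cite{DS}. Differentiating a fractional moment at $p=1$, as in Lemma~\ref{lem:gate}, is the device of Kahane and Peyri\`ere \cite{KP}.

\subsection{Scope and organization}

The theorem holds for every fixed $q$ and $k$, including qubits. We do not treat growing $k$, periodic chains or additive error, and we give no rate for the $o(1)$ terms.

Section~\ref{sec:setup} fixes notation. Section~\ref{sec:two} proves the two-copy determinant. Section~\ref{sec:wall} derives a formula for $k$ copies on an interval of length $O(d)$. Section~\ref{sec:global} joins the intervals and proves Theorem~\ref{thm:main}.

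\section{Setup}\label{sec:setup}

The letter $C$ and the $O(\cdot)$ notation refer to constants that depend only on $q$ and $k$. Until Section~\ref{sec:global} we work on an interval $I=\{1,\dots,L\}$, $L\ge2$, and put $D=q^L$. \emph{Bond} $x$ lies between sites $x$ and $x+1$. Bonds $0$ and $L$ are the \emph{ends}, and the others are \emph{interior}. A \emph{double layer} is the moment map of two consecutive layers.

\subsection{Strings}

Operators on $k$ copies of $I$ carry the inner product $\langle X,Y\rangle=D^{-k}\tr X^*Y$. We write $\kb XY$ for the map $Z\mapsto\langle Y,Z\rangle X$.

\begin{definition}[Strings]
A \emph{string} $\sigma$ assigns a permutation $\sigma_i\in S_k$ to each site $i$. We identify it with the operator that permutes the copies of each site accordingly. A permutation $\pi$ also denotes the constant string. For a transposition $t$, the string $t_X$ equals $t$ on $X$ and the identity elsewhere. The span of all strings is $\cV$.
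\end{definition}

Strings are unit vectors, and two strings that differ at $j$ sites have inner product in $[0,q^{-j}]$.

Let $\Pi_A$ be the moment map of a Haar unitary on $A\subseteq I$, so that $\Pi=\Pi_I$. These maps are orthogonal projections. They commute for disjoint sets, and $\Pi_{A'}$ absorbs $\Pi_A$ on either side when $A\subseteq A'$. By Schur--Weyl duality, on the sites of $A$,
\begin{equation}\label{eq:wg}
\Pi_A=\sum_{\pi,\pi'}c_A(\pi,\pi')\kb{\pi}{\pi'},\qquad c_A=\mathrm{Id}+O(q^{-|A|}),\qquad\sum_{\pi,\pi'}|c_A(\pi,\pi')|\le C_1,
\end{equation}
where $c_A$ is the pseudo-inverse of the Gram matrix of the constant strings and $C_1=C_1(q,k)\ge1$. Every circuit of depth at least two maps into $\cV$ and vanishes on $\cV^\perp$. From now on we restrict all maps to $\cV$ and extend them by zero.

\subsection{Four norms}

The Choi operator of a map $\Theta$ is
\[
J(\Theta)=D^k\sum_{a,b}\Theta(\kb ab)\otimes\kb ab ,
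\]
where $a,b$ run over the standard basis. Thus $J(\kb XY)=X\otimes\overline Y$.

\begin{definition}[Norms]
Let $\|\Theta\|$ be the operator norm of $\Theta$ for the inner product above, and let $\|\Theta\|_J$ be the operator norm of $J(\Theta)$. Let $\|\Theta\|_{\max}$ be the maximum of $|\langle\sigma,\Theta\tau\rangle|$ over strings. Let $\|\Theta\|_1$ be the least value of $\sum|c(\sigma,\tau)|$ over all expansions $\Theta=\sum c(\sigma,\tau)\kb\sigma\tau$.
\end{definition}

Directly from the definitions,
\begin{equation}\label{eq:norms}
\|\Theta\|_{\max}\le\|\Theta\|\le\|\Theta\|_1,\qquad\|\Theta\|_J\le\|\Theta\|_1,\qquad\|P\Theta P\|_1\le\|P\|_1^2\,\|\Theta\|_{\max}
\end{equation}
for any map $P$. Composing $\Theta$ on either side with a moment map does not increase $\|\Theta\|_J$, because it averages unitary conjugates of $J(\Theta)$.

The \emph{Choi state} of a unitary $U$ is the pure state $\rho$ with vector $D^{-1/2}\sum_aU|a\rangle\otimes|a\rangle$. It lives on $L$ \emph{output legs} and $L$ \emph{input legs}. For the moment map $\Theta$ of any random $U$,
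\begin{equation}\label{eq:choi}
J(\Theta)=D^{2k}\,\EE\rho^{\otimes k},\qquad\langle\sigma,\Theta\tau\rangle=\EE\tr\bigl[(\sigma^{-1}\otimes\tau^{-1})\rho^{\otimes k}\bigr].
\end{equation}

Put $\Psi=\Psi_I=\sum_\pi\kb\pi\pi$. Then $J(\Psi)=k!\,P_{\mathrm{sym}}$, where $P_{\mathrm{sym}}$ projects onto the symmetric subspace of the $k$ copies of all legs. Call $\Theta$ \emph{symmetric} if $J(\Theta)$ is Hermitian and supported on that subspace. Real combinations of moment maps are symmetric. For symmetric $\Theta$ we have
\begin{equation}\label{eq:dom}
\pm\Theta\preceq\frac{\|\Theta\|_J}{k!}\,\Psi .
\end{equation}
Since $\|\Pi-\Psi\|_1=O(q^{-L})$ by \eqref{eq:wg}, it follows that, as $L\to\infty$,
\begin{equation}\label{eq:eps}
\varepsilon_k(L,d)=\bigl(1+O(q^{-L})\bigr)\,\|\Phi-\Pi\|_J/k!\,.
\end{equation}

\subsection{The spectral gap}

We use the following published input. On any interval, the operator $\sum_x(1-\Pi_{\{x,x+1\}})$, summed over the interior bonds, has as its kernel the range of the Haar projection of that interval. Its gap is at least some $\delta=\delta(q,k)>0$, whatever the length \cite{BHH}. The detectability lemma \cite{AAV} then gives, with $\theta=(1+\delta/4)^{-1/2}<1$,
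\begin{equation}\label{eq:gap}
\Bigl\|\prod_x\Pi_{\{x,x+1\}}-\Pi\Bigr\|\le\theta
\end{equation}
for every interval and every order of the factors.

\section{The annihilation formula for two copies}\label{sec:two}

In this section $k=2$, and we write $\Phi^{(2)}$ and $\Pi^{(2)}$ for the moment maps.

\subsection{Walls}

Let $S_i$ be the swap at site $i$, and put $S_X=\prod_{i\in X}S_i$. Under the normalized trace, the $S_i$ are independent random signs with mean $1/q$. Add an independent uniform sign $s_0$ and set $s_x=s_0S_1\cdots S_x$ for $0\le x\le L$. Then
\[
K(x,y):=\EE\,s_xs_y=q^{-|x-y|}.
\]
The \emph{walls} of $X\subseteq I$ are the bonds $x$ such that exactly one of $x,x+1$ is in $X$. The string $S_X$ is the product of $s_x$ over these walls. Hence $\cV$ is the space of even functions of $s_0,\dots,s_L$.

The gate on bond $x$ fixes $1$ and $S_xS_{x+1}$. It sends each of $S_x,S_{x+1}$ to $\frac\gamma2(1+S_xS_{x+1})$. Equivalently, if $F_0$ and $F_1$ do not depend on $s_x$, it acts by
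\begin{equation}\label{eq:rule}
F_0+s_xF_1\longmapsto F_0+\tfrac\gamma2(s_{x-1}+s_{x+1})F_1 .
\end{equation}
We use this rule for odd functions too. Thus a wall steps left or right with weight $\gamma/2$, walls at the ends stay put, and two walls on one bond annihilate because $s_x^2=1$.

\subsection{Ghost pairs}

On an infinite chain run forever, two walls at $x<y$ annihilate with total weight $q^{-(y-x)}$, since gates preserve the trace and all other histories lose their weight. This is the analogue of the pairwise annihilation weight of \cite{Sni}. It enters the next definition.

\begin{definition}[Walls with ghost pairs subtracted]
For a set of bonds $W=\{x_1<\dots<x_m\}$ with $m$ even, put
\[
\omega_W=\Pf\bigl(s_{x_i}s_{x_j}-q^{-(x_j-x_i)}\bigr)_{i<j},\qquad\omega_\emptyset=1 .
\]
\end{definition}

In each term of the expansion, some pairs of walls are ghost pairs and the remaining walls are survivors. The Pfaffian factorizes:
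\begin{equation}\label{eq:product}
\omega_W=s_{x_1}\prod_{i=2}^m\bigl(s_{x_i}-q^{-(x_i-x_{i-1})}s_{x_{i-1}}\bigr).
\end{equation}
To see this, put $u_i=q^{-(x_i-x_{i-1})}s_{x_{i-1}}s_{x_i}$, so that $\omega_W=\prod_is_{x_i}\cdot\Pf(1-u_{i+1}\cdots u_j)_{i<j}$. Regard the $u_i$ as variables. The last Pfaffian is affine in $u_2$ and vanishes at $u_2=1$, where two rows agree. At $u_2=0$ it is affine in $u_3$ and vanishes at $u_3=1$. At $u_2=u_3=0$ it equals the Pfaffian with the first two rows and columns removed. By induction it is $\prod_{i\ge2}(1-u_i)$, which proves \eqref{eq:product}. For odd $m$ we define $\omega_W$ by \eqref{eq:product}.

\subsection{The determinant}

Let $w(z,y)$ be the total weight of the paths of a single wall from $z$ to $y$ through the circuit, and put
\[
G(y,x)=\sum_zw(z,y)K^{-1}(z,x).
\]

\begin{theorem}[Two-copy formula]\label{thm:two}
We have
\[
\Phi^{(2)}=\sum_{|W|=|W'|\text{ even}}\det\bigl(G(y,x)\bigr)_{y\in W,\,x\in W'}\;\kb{\omega_W}{\omega_{W'}} .
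\]
\end{theorem}

\begin{proof}
Let $\mathcal H$ be the span of $s_0,\dots,s_L$. Put $\xi_0=s_0$ and $\xi_x=(s_x-s_{x-1}/q)/\sqrt{1-q^{-2}}$. Given the earlier signs, $\xi_x$ has mean $0$ and second moment $1$. So the products $\xi_{x_1}\cdots\xi_{x_m}$, $x_1<\dots<x_m$, form an orthonormal basis of the functions of the signs. Sending $\xi_{x_1}\wedge\dots\wedge\xi_{x_m}$ to this product identifies the exterior algebra of $\mathcal H$ isometrically with that function space.

The $i$th factor in \eqref{eq:product} is a combination of the $\xi_x$ with $x_{i-1}<x\le x_i$, where $x_0=-1$. Therefore $\omega_W$ corresponds to the wedge product of these factors, which equals $s_{x_1}\wedge\dots\wedge s_{x_m}$.

Consider the gate on bond $x$. If $x\notin W$, it fixes $\omega_W$. If $x\in W$ has neighbours $u<x<v$ in $W$, the factors of \eqref{eq:product} that involve $x$ multiply to
\[
s_x\bigl(s_v+q^{u-v}s_u\bigr)-q^{x-v}-q^{u-x}s_us_v .
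\]
This expression is also valid at $x=u$ and $x=v$, where it vanishes. If $x$ is the first or last wall, the expression again consists of multiples of $s_x$, $q^x$ and $q^{-x}$. Now $q^{\pm x}=\frac\gamma2(q^{\pm(x-1)}+q^{\pm(x+1)})$. By \eqref{eq:rule}, the gate therefore sends $\omega_W$ to $\gamma/2$ times the sum of the two vectors in which $x$ is moved to $x\pm1$, a collision contributing zero.

So each gate, and hence the circuit, acts as the exterior power of its restriction to $\mathcal H$. For the circuit, this restriction sends $s_z$ to $\sum_yw(z,y)s_y$, so it equals $\sum_{x,y}G(y,x)\kb{s_y}{s_x}$. Taking exterior powers and keeping the even degrees gives the formula.
\end{proof}

\subsection{The one-wall term}

Let $b_j$ be the law of a simple random walk after $j$ steps, and put
\[
f(z)=\frac{q^2+1}{q^2-1}\bigl(\gamma^{d-1}b_{d-1}(z)-\gamma^{d+1}b_{d+1}(z)\bigr).
\]
It vanishes for $|z|>d+1$. Since $1-\gamma^2=(\frac{q^2-1}{q^2+1})^2$ and $\sum_z|b_{d-1}(z)-b_{d+1}(z)|\to0$,
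\begin{equation}\label{eq:mass}
\sum_zf(z)=\frac{q^2-1}{2q}\gamma^d,\qquad\sum_z|f(z)|=(1+o(1))\frac{q^2-1}{2q}\gamma^d\qquad(d\to\infty).
\end{equation}
The \emph{bulk} of $I$ is the set of even bonds at distance more than $4d$ from both ends.

\begin{proposition}\label{prop:onewall}
Fix $B$. For $d$ large and $2d\le L\le Bd$,
\[
\Bigl\|\Phi^{(2)}-\Pi^{(2)}-\sum_{x\in\mathrm{bulk}}\sum_yf(y-x)\bigl(\kb{S_{\le y}}{S_{\le x}}+\kb{S_{>y}}{S_{>x}}\bigr)\Bigr\|_1\le Cd\gamma^d,
\]
where $C$ does not depend on $B$.
\end{proposition}

\begin{proof}
The matrix $K^{-1}$ is tridiagonal with bounded entries. For interior $x$,
\[
G(y,x)=\frac{q^2+1}{q^2-1}\Bigl(w(x,y)-\tfrac\gamma2w(x-1,y)-\tfrac\gamma2w(x+1,y)\Bigr).
\]
Let $x$ be at distance more than $4d$ from the ends. Walls on odd bonds move in the first layer, and walls on even bonds start moving in the second. Hence $G(y,x)=0$ for odd $x$, and $G(y,x)=f(y-x)$ for even $x$.

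Write $G=E+H$, where $E$ has entry $1$ at $(0,0)$ and $(L,L)$ and is zero elsewhere. We claim that $\sum_y|H(y,x)|\le C\gamma^d$ for every $x$. A wall that ends at an interior bond has made at least $d-1$ steps. So the sum of $w(z,y)$ over interior $y$ is at most $\gamma^{d-1}$, which handles these $y$. Next, $\sum_yw(z,y)q^{-y}=q^{-z}$, and $q^{-L}\le\gamma^{2d}$. Thus $w(z,0)=K(0,z)+O(\gamma^d)$, and $G(0,x)=\delta_{0x}+O(\gamma^d)$. The end $L$ is symmetric, and the claim follows.

Expand the determinants in Theorem~\ref{thm:two} into products of entries of $E$ and $H$. By \eqref{eq:product}, $\omega_W$ is a combination of strings with total absolute coefficient at most $2^{|W|}$. So the terms with $j$ entries of $H$ have total $\|\cdot\|_1$-norm at most $4^{j+3}(CL\gamma^d)^j/j!$. The terms with $j\ge2$ contribute $O(L^2\gamma^{2d})$.

The terms with $j=0$ give $\kb11+\kb{\omega_{\{0,L\}}}{\omega_{\{0,L\}}}$. Since $\omega_{\{0,L\}}=S_I-q^{-L}$, this is $\Pi^{(2)}+O(q^{-L})$.

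A term with $j=1$ contains exactly one entry of $E$, by parity. Those with $x$ within $4d$ of an end contribute $O(d\gamma^d)$. The others give
\[
f(y-x)\bigl(\kb{\omega_{\{0,y\}}}{\omega_{\{0,x\}}}+\kb{\omega_{\{y,L\}}}{\omega_{\{x,L\}}}\bigr),\qquad x\in\mathrm{bulk}.
\]
Here $\omega_{\{0,y\}}=S_{\le y}-q^{-y}$ and $\omega_{\{y,L\}}=S_{>y}-q^{y-L}$, and likewise for $x$. The subtracted constants are at most $q^{-2d}$, so they contribute $O(L\gamma^{3d})$.
\end{proof}

\section{The wall formula for $k$ copies}\label{sec:wall}

\subsection{The theorem}

We return to general $k$. Define
\begin{equation}\label{eq:Gamma}
\Gamma_I=\Psi_I+\sum_{\pi\in S_k}\ \sum_{t}\ \sum_{x\in\mathrm{bulk}}\ \sum_yf(y-x)\,\kb{\pi\,t_{>y}}{\pi\,t_{>x}},
\end{equation}
where $t$ runs over the $\binom k2$ transpositions. The map $\Gamma_I$ is symmetric. Indeed, $J(\Gamma_I)$ is $k!\,P_{\mathrm{sym}}$ times the Hermitian operator $1+\sum_{t,x,y}f(y-x)\,t_{>y}\otimes t_{>x}$, which commutes with $P_{\mathrm{sym}}$.

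\begin{theorem}[Wall formula]\label{thm:wall}
Fix $B$. For $d$ large and $2k!\,d\le L\le Bd$,
\[
\|\Phi-\Gamma_I\|_J\le Cd\gamma^d,
\]
where $C$ does not depend on $B$.
\end{theorem}

The proof has four parts. We bound a fractional moment of the purity across one gate, and then across the circuit. We deduce that pairs of copies account for all matrix elements up to an error exponentially smaller than $\gamma^d$. Finally, we convert this into a bound on the Choi operator at a cost of $e^{\eta L}$, with $\eta$ arbitrarily small.

\subsection{One gate}

For a state $\rho$ and a set $X$ of legs, let $\Delta_X$ be the marginal $\rho_X$ minus the maximally mixed state. Define the \emph{excess purity}
\[
e_X=\|\Delta_X\|_{\mathrm{HS}}^2=\tr\rho_X^2-q^{-|X|}\in[0,1],
\]
where $\|\cdot\|_{\mathrm{HS}}$ is the unnormalized Hilbert--Schmidt norm.

\begin{lemma}[One gate]\label{lem:gate}
There are $p\in(1,3/2]$ and $\beta_\pm>0$, depending only on $q$, such that $\beta=\beta_-+\beta_+$ satisfies $\beta^p<\gamma$ and the following holds. Apply a Haar gate to legs $a,b$ of any state, and let $R$ be a set of other legs. Then the excess purities $e'$ after the gate and $e$ before it satisfy
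\[
\bigl(\EE\,(e'_{R\cup\{a\}})^p\bigr)^{1/p}\le\beta_-\,e_R+\beta_+\,e_{R\cup\{a,b\}} .
\]
\end{lemma}

\begin{proof}
Put $N=q^2$, and let $V$ be the gate. For a traceless Hermitian $H$ on $ab$ with $\tr H^2=1$, let
\[
Y_H=q^{-1}\|\tr_b(VHV^*)\|_{\mathrm{HS}}^2 .
\]
This is the squared length of the projection of $VHV^*$ onto a fixed subspace of dimension $N-1$, inside the space of traceless Hermitian matrices, which has dimension $N^2-1$.

\emph{Two moments of $Y_H$.} The mean and second moment are conjugation-invariant homogeneous polynomials in $H$, of degrees two and four. So $\EE Y_H$ is constant, and $\EE Y_H^2$ is an affine function of $\tr H^4$. Averaging over the unit sphere gives $\EE Y_H=1/(N+1)$. Two evaluations determine the affine function $v=\Var Y_H/(\EE Y_H)^2$.

First, let $H$ be uniform on the sphere. Then $Y_H$ has the law $\mathrm{Beta}(\frac{N-1}2,\frac{N^2-N}2)$. Wick's formula for the traceless Gaussian ensemble gives the mean of $\tr H^4$. The averages are
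\[
\tr H^4=\frac{2N^2-3}{N(N^2+1)},\qquad v=\frac{2N}{N^2+1}.
\]
Second, let $H$ be proportional to a rank-one projection minus $1/N$. Then $Y_H$ is proportional to $\tr\psi_a^2-1/q$ for a Haar-random pure state $\psi$ on $ab$. This purity has mean $2q/(N+1)$ and variance $2(N-1)^2/((N+1)^2(N+2)(N+3))$ \cite{SC}. Hence
\[
\tr H^4=\frac{N^2-3N+3}{N(N-1)},\qquad v=\frac{2N}{(N+2)(N+3)}.
\]
The line through these two points is
\[
v=\frac{2(N^2-5)}{N(N^2-9)}-\frac{10(N^2-1)}{(N^2-4)(N^2-9)}\Bigl(\tr H^4-\frac1N\Bigr).
\]
Since $\tr H^4\ge1/N$ and $N\ge4$, we always have $v\le11/14$. H\"older's inequality now gives, for $1\le p\le2$,
\[
(\EE Y_H^p)^{1/p}\le y_p:=\frac{(25/14)^{(p-1)/p}}{N+1}<1 .
\]

\emph{The gate.} Let $(E_\alpha)$ be a Hilbert--Schmidt orthonormal basis of Hermitian operators on $R$. Write
\[
\Delta_{R\cup\{a,b\}}=\Delta_R\otimes\frac1N+\sum_\alpha c_\alpha\,E_\alpha\otimes H_\alpha ,
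\]
with real $c_\alpha$ and traceless Hermitian unit vectors $H_\alpha$. By orthogonality,
\[
\sum_\alpha c_\alpha^2=e_{R\cup\{a,b\}}-\frac{e_R}N,\qquad e'_{R\cup\{a\}}=\frac{e_R}q+q\sum_\alpha c_\alpha^2Y_{H_\alpha}.
\]
Minkowski's inequality gives the claimed bound with $\beta_-=(1-y_p)/q$ and $\beta_+=qy_p$.

\emph{The choice of $p$.} At $p=1$ we have $\beta=\gamma$, and the derivative of $p\ln\beta$ there is
\[
\ln\gamma+\frac{N-1}{2N}\ln\frac{25}{14}.
\]
For $q=2$ this is negative because $(25/14)^3<5.7<5.9<(5/4)^8$. For $q\ge3$ it is negative because $\gamma\le3/5$ and $25/14<(5/3)^2$. Any $p>1$ close enough to $1$ therefore works.
\end{proof}

\subsection{The ghost bound}

\begin{proposition}\label{prop:ghost}
Let $\rho$ be the Choi state of the brickwork of depth $d$ on $I$. If $X$ omits at least $u$ input legs, then
\[
\EE\,e_X^{3/2}\le(L\beta^{d-1}+q^{-u})^p .
\]
For a Haar unitary on $I$, we have $\EE\,e_X^{3/2}\le q^{-u}$.
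\end{proposition}

\begin{proof}
Let $Y$ and $Z$ be the output and input parts of $X$. Remove the gates one by one, starting from the last. A gate that does not sit on a wall of $Y$ leaves $e_X$ unchanged. For a gate on a wall, apply Lemma~\ref{lem:gate} conditionally on the earlier gates, followed by Minkowski's inequality.

This bounds $(\EE e_X^p)^{1/p}$ by a sum over histories of annihilating walls. A step has weight $\beta_+$ if it enlarges $Y$ and $\beta_-$ if it shrinks $Y$. Each history is multiplied by the excess purity of its final set in the Choi state of the identity.

Since $\beta<1$, the weights are probabilities. At each step a wall tosses a coin, and with probability $1-\beta$ the toss fails and the history is discarded. Let walls that have annihilated or reached an end go on tossing as ghosts, whose failures have no effect. Every initial wall then has its own infinite sequence of independent tosses.

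A real wall that finishes on an interior bond has moved in every layer, except possibly the first one removed. So its first $d-1$ tosses succeeded. The histories with such a wall thus have total weight at most $L\beta^{d-1}$, and their final excess purity is at most $1$.

In all other histories the final output set is $\emptyset$ or $I$. The final excess purity is then $0$ or at most $q^{-|I\setminus Z|}\le q^{-u}$, respectively. Since $e_X^{3/2}\le e_X^p$, the first claim follows.

For a Haar unitary, solving the $2\times2$ Gram system gives $\Pi^{(2)}S_Z=\alpha1+\alpha'S_I$ with $0\le\alpha\le q^{-|Z|}$ and $0\le\alpha'\le q^{-|I\setminus Z|}$. By \eqref{eq:choi}, $\EE\tr\rho_X^2=\langle S_Y,\Pi^{(2)}S_Z\rangle\le q^{-|X|}+q^{-u}$. This proves the second claim.
\end{proof}

\subsection{Matrix elements}

For $\pi\in S_k$ and a transposition $t=(i\,j)$, let $\iota_{\pi,t}$ place a two-copy operator on copies $i,j$, put the identity on the other copies, and multiply on the left by $\pi$. It is an isometry, it sends $S_X$ to $\pi t_X$, and it intertwines the two-copy and $k$-copy moment maps of each gate. Define
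\[
\cL(\Xi)=\frac12\sum_{\pi,t}\iota_{\pi,t}\,\Xi\,\iota_{\pi,t}^*,\qquad\cN_d=\Phi-\Pi-\cL\bigl(\Phi^{(2)}-\Pi^{(2)}\bigr).
\]
Gates act as self-adjoint maps, so $\iota_{\pi,t}^*$ intertwines them as well. Consequently, composing $\cN_d$ with the appropriate double layer on either side gives $\cN_{d+2}$.

\begin{proposition}\label{prop:max}
We have $\|\cN_d\|_{\max}\le C(L\beta^{d-1})^p+Cq^{-L/k!}$.
\end{proposition}

\begin{proof}
The number $\langle\sigma,\cN_d\tau\rangle$ does not change when $\sigma$ and $\tau$ are multiplied on the left by the same constant string. So we may assume that $\tau$ is the identity at $L/k!$ or more sites.

Write $\rho=\rho_0+\Delta$, where $\rho_0$ is maximally mixed on all legs, and expand \eqref{eq:choi} for both $\Phi$ and $\Pi$. There is one term for each set $A\subseteq\{1,\dots,k\}$ of copies that carry $\Delta$. The terms with $A=\emptyset$ cancel in $\Phi-\Pi$. Those with $|A|=1$ vanish, because $\EE\Delta=0$. For $A=\{i,j\}$ and $t=(i\,j)$, the difference of the two terms is
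\begin{equation}\label{eq:pair}
\bigl\langle\sigma,\ \iota_{1,t}(\Phi^{(2)}-\Pi^{(2)})\iota_{1,t}^*\,\tau\bigr\rangle .
\end{equation}

Suppose $|A|\ge3$. Let $X_j$ be the set of legs at which $\sigma^{-1}\otimes\tau^{-1}$ moves copy $j$. On copy $j$, trace out the legs outside $X_j$. What remains is a contraction of $k$ tensors in which each index is paired with an index of a different tensor. Contracting two tensors along all their shared indices is submultiplicative for the Hilbert--Schmidt norm. So the term is at most $\prod_{j\in A}e_{X_j}^{1/2}$ in absolute value, and its mean is at most $\max_j\EE e_{X_j}^{3/2}$ by H\"older's inequality. Each $X_j$ omits at least $L/k!$ input legs, so Proposition~\ref{prop:ghost} gives the required bound for both $\Phi$ and $\Pi$.

It remains to compare \eqref{eq:pair} with $\cL$. The map $\Phi^{(2)}-\Pi^{(2)}$ commutes with left multiplication by $S_I$. Hence the summands of $\cL$ with $\pi=1$ and $\pi=t$ are equal, and together they give \eqref{eq:pair}.

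If $\pi\notin\{1,t\}$, then $\pi$ moves a copy outside $\{i,j\}$. The map $\iota_{\pi,t}^*$ is a tensor product of single-site contractions. At a site where $\tau$ is the identity, it produces the normalized partial trace of $\pi^{-1}$ over the copies outside $\{i,j\}$, which has norm at most $1/q$. So $\iota_{\pi,t}^*\tau$ has norm at most $q^{-L/k!}$, and these summands contribute $O(q^{-L/k!})$.
\end{proof}

\subsection{Smoothing}

Let $A_1,A_2,\dots$ be intervals in $I$, any two of which are separated by at least one site. The projections $1-\Pi_{A_j}$ commute. Let $P_{\ge u}$ project onto the subspace where at least $u$ of them equal $1$.

\begin{lemma}[Many defects]\label{lem:defects}
For any double layer $T$, both $\|TP_{\ge u}\|$ and $\|P_{\ge u}T\|$ are at most $\theta^u$.
\end{lemma}

\begin{proof}
The map $T$ contains one gate on each interior bond. Put the bonds that touch $A_j$ into one group, and let each remaining bond be a group by itself. The groups lie along a line. Two neighbouring groups fail to commute only through one pair of adjacent gates. Any orientation of a line is acyclic, so $T$ is the product, in some order, of the products within the groups.

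Let $T_j$ be the product for the group of $A_j$, and let $\hat A_j$ be the interval it acts on. Put $R_j=\Pi_{A_j}+\theta^{-1}(1-\Pi_{A_j})$, which commutes with all other groups. Both $T_j$ and $R_j$ fix the range of $\Pi_{\hat A_j}$ pointwise and preserve its orthogonal complement. On that complement their norms are at most $\theta$, by \eqref{eq:gap}, and $\theta^{-1}$.

Thus $\|T_jR_j\|\le1$ and $\|T\prod_jR_j\|\le1$. Since $\|(\prod_jR_j)^{-1}P_{\ge u}\|\le\theta^u$, the first bound follows. The second follows because $T^*$ is also a double layer.
\end{proof}

\begin{lemma}[Smoothing]\label{lem:smooth}
For each $\eta>0$ there are integers $h,L_0$ such that, for $L\ge L_0$, all double layers $T,T'$ and every map $\Xi$ on $\cV$,
\begin{align}
\|T^h\,\Xi\,T'^h\|_J&\le e^{\eta L}\|\Xi\|,\label{eq:sa}\\
\|T^h\,\Xi\,T'^h\|&\le e^{\eta L}\max_{0\le i,j<h}\|T^i\,\Xi\,T'^j\|_{\max}+e^{-L/\eta}\|\Xi\|.\label{eq:sb}
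\end{align}
\end{lemma}

\begin{proof}
Fix a large integer $b$ and let $L\ge b^2$. Place $\lfloor L/(b+1)\rfloor$ blocks of $b$ sites in $I$, separated by single sites. Put $u=\lceil L/b^2\rceil$ and $P=1-P_{\ge u}$.

Expand $P$ in terms of the projections $\Pi_{A_j}$. It is a signed sum of at most $3^{L/b}$ products, each of which omits fewer than $u$ blocks. On $\cV$, such a product equals $\prod_A\Pi_A$ over a partition of $I$ into blocks and single sites. The partition has at most $3L/b+b\le4L/b$ parts. By \eqref{eq:wg}, for $b$ large enough,
\[
\|P\|_1\le3^{L/b}C_1^{4L/b}\le e^{\eta L/3}.
\]
Partitioning into single sites shows that the identity of $\cV$ has $\|\cdot\|_1$-norm at most $C_1^L$. So $\|\Theta\|_J\le C_1^{2L}\|\Theta\|$ for every $\Theta$, by \eqref{eq:norms}. By Lemma~\ref{lem:defects}, $T(1-P)$ and $(1-P)T'$ have norm at most $\zeta=\theta^{L/b^2}$. Choose $h$, independently of $L$, so that $\zeta^h\le C_1^{-2L}e^{-2L/\eta}$.

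For \eqref{eq:sa}, use the identity
\[
T^h=\sum_{i=0}^{h-1}T^{h-i}P\bigl(T(1-P)\bigr)^i+\bigl(T(1-P)\bigr)^h
\]
and its mirror image for $T'^h$. The two sums produce $h^2$ terms of the form $T^{h-i}P\,\Xi'PT'^{h-j}$ with $\|\Xi'\|\le\|\Xi\|$. The outer factors are moment maps, so each term has $\|\cdot\|_J$-norm at most $\|P\|_1^2\|\Xi\|$. The remaining terms have total operator norm at most $3\zeta^h\|\Xi\|$. Hence
\[
\|T^h\Xi T'^h\|_J\le\bigl(h^2e^{2\eta L/3}+3C_1^{2L}\zeta^h\bigr)\|\Xi\| .
\]

For \eqref{eq:sb}, iterate $\|T\Theta\|\le\|P\Theta\|+\zeta\|\Theta\|$ to get $\|T^h\Theta\|\le\sum_{i<h}\|PT^i\Theta\|+\zeta^h\|\Theta\|$. Doing the same on the right gives
\[
\|T^h\Xi T'^h\|\le\sum_{i,j<h}\|PT^i\,\Xi\,T'^jP\|+(h+1)\zeta^h\|\Xi\| .
\]
Apply \eqref{eq:norms} to each summand. Both claims follow for large $L$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
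Choose $\kappa$ with $\max(\beta^p,\gamma^2)<\kappa<\gamma$. Choose $\eta>0$ so small that $e^{2\eta B}\kappa<\gamma$ and $e^{-1/\eta}<\kappa$, and take $h$ from Lemma~\ref{lem:smooth}.

For large $d$, Proposition~\ref{prop:max} gives $\|\cN_{d'}\|_{\max}\le\kappa^d$ whenever $d-8h\le d'\le d$. Also $\|\cN_{d'}\|\le C$. Apply \eqref{eq:sb} to $\cN_{d-8h}$, and then \eqref{eq:sa} to $\cN_{d-4h}$. For large $d$ this yields
\[
\|\cN_d\|_J\le e^{\eta L}\bigl(e^{\eta L}\kappa^d+Ce^{-L/\eta}\bigr)\le\gamma^d .
\]

Next, $\|\cL(\Xi)\|_1\le C\|\Xi\|_1$. Since $\pi t_{\le y}=(\pi t)t_{>y}$, the map $\cL$ sends the sum in Proposition~\ref{prop:onewall} to $\Gamma_I-\Psi_I$. That proposition and $\|\Pi-\Psi_I\|_1=O(q^{-L})$ finish the proof.
\end{proof}

\section{Proof of the limit profile}\label{sec:global}

Let $n\to\infty$ with $n\gamma^d$ bounded above and below by positive constants. From now on, constants may also depend on these bounds. Fix an even integer $B\ge10\,k!$. Constants do not depend on $B$, but the $o(1)$ terms may. We let $B\to\infty$ at the end.

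\subsection{Cutting the chain}

Put $m=\lfloor n/(Bd)\rfloor$, $c_j=jBd$ for $0\le j<m$, and $c_m=n$. The intervals $I_j=(c_{j-1},c_j]$ have lengths between $Bd$ and $2Bd$. For $0<j<m$, the \emph{patch} $M_j=(c_j-2d,c_j+2d]$ straddles the bond $c_j$. For an interval $R$, write $\Phi_R$ for the moment map of the gates inside $R$.

The gates on bond $c_j$, together with all gates in their forward light cone, act inside $M_j$. They can be moved to the end of the circuit, where $\Pi_{M_j}$ absorbs them. So $\Pi_{M_j}\Phi$ does not change when the gates on bond $c_j$ are deleted.

Multiply $\Phi$ on the left by $1=\prod_j(\Pi_{M_j}+(1-\Pi_{M_j}))$ and expand. Call $c_j$ a \emph{cut} when $\Pi_{M_j}$ is chosen. The cuts divide the chain into \emph{runs} $R$, each a union of consecutive intervals $I_j$, and
\begin{equation}\label{eq:runs}
\Phi=\sum_{\text{sets of cuts}}\Bigl(\prod_{c_j\text{ cut}}\Pi_{M_j}\Bigr)\bigotimes_{\text{runs }R}\cR_R,\qquad\cR_R=\Bigl(\prod_{M_j\subset R}(1-\Pi_{M_j})\Bigr)\Phi_R .
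\end{equation}
Each $\cR_R$ is symmetric.

\subsection{The weight of a run}

\begin{lemma}\label{lem:runs}
For large $d$ there are numbers $w_r$, $r\ge0$, with $\sum_rw_r\le Cd\gamma^d$, such that
\[
\pm(\Phi_{I_j}-\Gamma_{I_j})\preceq w_0\Psi_{I_j},\qquad\pm\cR_R\preceq w_r\Psi_R
\]
for every $j$ and every run $R$ containing $r\ge1$ patches.
\end{lemma}

\begin{proof}
By \eqref{eq:dom}, it suffices to bound $\|\cdot\|_J$-norms. Theorem~\ref{thm:wall} gives $w_0\le Cd\gamma^d$. Fix $r_0=r_0(q,k)$ with $\theta^{r_0/4}\le\gamma$.

\emph{Short runs.} Let $1\le r<r_0$. Theorem~\ref{thm:wall} applies to $R$. For a patch $M\subset R$, the map $1-\Pi_M$ kills every term of $\Gamma_R$ whose output string is constant on $M$. The other terms have $y$ among at most $4d$ bonds, so their coefficients have absolute sum $O(d\gamma^d)$. Each factor $1-\Pi_{M_j}$ at most doubles the $\|\cdot\|_J$-norm. Hence $\|\cR_R\|_J\le2^{r_0}Cd\gamma^d$.

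\emph{Long runs.} Let $r\ge r_0$. For $0\le i\le d/2+1$, let $Q_i$ be the product of $1-\Pi_A$ over the patches of $R$, each enlarged by $2i$ sites on both sides. The enlarged patches lie inside $R$ and are separated from one another.

Let $A^+$ be $A$ enlarged by two sites on both sides. A layer maps the range of $\Pi_{A'}$ into that of $\Pi_{A''}$, where $A''$ is the interval $A'$ with its two extreme sites removed. So a double layer $T$ maps the range of $\Pi_{A^+}$ into that of $\Pi_A$. It follows that $Q_iT=Q_iTQ_{i+1}$. By Lemma~\ref{lem:defects}, $\|Q_iT\|\le\theta^r$.

Choose $\eta$ by $e^{4B\eta}=\theta^{-1/8}$, and take $h$ from Lemma~\ref{lem:smooth}. Write $\Phi_R=T^h\Phi'T'^h$, where $\Phi'$ has depth $d-4h$. Then
\[
\cR_R=Q_0\,T^h\,(Q_h\Phi')\,T'^h,\qquad\|Q_h\Phi'\|\le\theta^{r(d/2-2h-1)} .
\]
Since $|R|\le4Bdr$, inequality \eqref{eq:sa} gives, for large $d$ and all $r$,
\[
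\|\cR_R\|_J\le2^r\,\theta^{-rd/8}\,\theta^{r(d/2-2h-1)}\le\theta^{rd/4}.
\]
The sum of these bounds over $r\ge r_0$ is at most $2\gamma^d$.
\end{proof}

\subsection{The gas of walls}

Put
\[
a_j=1+\tbinom k2\sum_{x\in\mathrm{bulk}(I_j)}\sum_y|f(y-x)|,\qquad a_j'=1+\tbinom k2\sum_{x\in\mathrm{bulk}(I_j)}\sum_yf(y-x).
\]
The bulks contain $\frac n2(1-O(1/B))$ bonds in total, and $\max_ja_j\to1$. By \eqref{eq:mass},
\begin{equation}\label{eq:prod}
\prod_ja_j\quad\text{and}\quad\prod_ja_j'\quad\text{both equal}\quad\exp\Bigl(\tbinom k2\lambda\Bigr)+O(1/B)+o(1).
\end{equation}
Also $\pm\Gamma_{I_j}\preceq a_j\Psi_{I_j}$, by \eqref{eq:norms} and \eqref{eq:dom}.

Expand $\bigotimes_j\Gamma_{I_j}$ using \eqref{eq:Gamma}. Call a term \emph{matched} if its output string is constant on every patch, and let $\Gamma^*$ be the sum of the matched terms. A matched term is specified by the permutation at site $1$ and by at most one wall $(t,x,y)$ in each $I_j$. So the coefficients of $\Gamma^*$ have sum $k!\prod_ja_j'$ and absolute sum $k!\prod_ja_j$. The terms with no wall add up to the map $\Psi$ of the whole chain.

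\begin{lemma}[Gluing]\label{lem:glue}
We have
\[
\Bigl\|\Bigl(\prod_j\Pi_{M_j}\Bigr)\bigotimes_j\Gamma_{I_j}-\Gamma^*\Bigr\|_1\to0 .
\]
Moreover, for large $n$ and every set of cuts,
\[
\Bigl\|\Bigl(\prod_{c_j\text{ cut}}\Pi_{M_j}\Bigr)\bigotimes_R\Psi_R\Bigr\|_1\le2\,k!\,.
\]
\end{lemma}

\begin{proof}
In every term, the output string is constant on each half of each patch. If the two values agree, $\Pi_{M_j}$ fixes the string. If they differ, the restriction to $M_j$ has inner product at most $q^{-2d}$ with every constant string. By \eqref{eq:wg}, its image is then a combination of strings with total absolute coefficient at most $C_1q^{-2d}$.

Sum over the terms from left to right. There are fewer than $k!$ ways to mismatch at each patch. So the unmatched terms contribute at most
\[
k!\prod_ja_j\cdot\bigl((1+k!\,C_1q^{-2d})^m-1\bigr).
\]
This tends to $0$, because $mq^{-2d}\le n\gamma^{2d}\to0$. The same count applies to the second claim, with every $a_j$ replaced by $1$. There the matched terms sum to $\Psi$, which has $\|\cdot\|_1$-norm at most $k!$.
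\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In \eqref{eq:runs}, split the map of each run consisting of a single interval as $\Gamma_{I_j}+(\Phi_{I_j}-\Gamma_{I_j})$. The \emph{main term} is $(\prod_j\Pi_{M_j})\bigotimes_j\Gamma_{I_j}$. Give each factor in every other term its weight $a_j$, $w_0$ or $w_r$.

If $\pm\Theta\preceq\Lambda$ and $\pm\Theta'\preceq\Lambda'$, then $\pm\Theta\otimes\Theta'\preceq\Lambda\otimes\Lambda'$. Such inequalities survive composition with a moment map, and $\pm\Theta\preceq\Lambda$ implies $\|\Theta\|_J\le\|\Lambda\|_J$. By Lemmas~\ref{lem:runs} and~\ref{lem:glue}, each term therefore has $\|\cdot\|_J$-norm at most $2\,k!$ times the product of its weights.

Record each run at its leftmost interval, and put $w=\sum_rw_r$. Since $a_j\ge1$, the terms other than the main one have total norm at most
\[
2\,k!\Bigl(\prod_j(a_j+w)-\prod_ja_j\Bigr)\le2\,k!\prod_ja_j\cdot(e^{mw}-1).
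\]
Here $mw\le Cn\gamma^d/B$. Together with Lemma~\ref{lem:glue}, this gives
\begin{equation}\label{eq:final}
\|\Phi-\Gamma^*\|_J\le O(1/B)+o(1).
\end{equation}

Every string fixes the basis vector in which all copies of all sites are in state $0$. So the corresponding diagonal entry of $J(\sum c(\sigma,\tau)\kb\sigma\tau)$ is $\sum c(\sigma,\tau)$. This entry gives a lower bound on the norm, and \eqref{eq:norms} gives an upper bound:
\[
k!\Bigl(\prod_ja_j'-1\Bigr)\le\|\Gamma^*-\Psi\|_J\le k!\Bigl(\prod_ja_j-1\Bigr).
\]
Combining this with \eqref{eq:eps}, \eqref{eq:prod}, \eqref{eq:final} and $\|\Pi-\Psi\|_J\to0$, we obtain
\[
\varepsilon_k(n,d)=\exp\Bigl(\tbinom k2\lambda\Bigr)-1+O(1/B)+o(1).
\]
By \eqref{eq:choi}, the same diagonal entry of $J(\Phi)$ is the left side of \eqref{eq:moments}. By \eqref{eq:final} it equals $k!\prod_ja_j'+O(1/B)+o(1)$. Since $B$ was arbitrary, both assertions follow.
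\end{proof}

\end{document}
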